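\documentclass[11pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gmh}{\widehat{\mathbb{G}}_m}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
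\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\newtheorem{nota}[subsubsection]{Notation}
\newtheorem{cons}[subsubsection]{Construction}
\numberwithin{equation}{subsubsection}

\begin{document}

\title{The number of isogeny classes of Jacobians over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For large $g$, the Jacobians of curves of genus $g$ over $\Fq$ are expected to fill about $q^{3g-3}$ isogeny classes. The lower bounds known to us have an exponent at most logarithmic in $g$. We prove a lower bound with exponent of order $g^{1/3}$, when $q$ is a large power of a prime in a suitable arithmetic progression. We also construct families of curves of any dimension $d$ with $q^{d-\varepsilon}$ distinct zeta functions, which is optimal up to $\varepsilon$. The main step is square-root cancellation, in arbitrary dimension, for the characters of a product of Igusa towers.
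\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
By a theorem of Tate, two curves over $\Fq$ have the same zeta function exactly when their Jacobians are isogenous. Let $I(g,q)$ be the number of zeta functions of curves of genus $g\geq 2$ over $\Fq$. We study the growth of $I(g,q)$ when $g$ is fixed and $q$ tends to infinity.

Counting curves gives $I(g,q)\ll q^{3g-3}$. The number of isogeny classes of abelian varieties of dimension $g$ has order $q^{g(g+1)/4}$, \cite{DH}, which is larger when $g\geq 10$. The heuristic of Shankar and Tsimerman in \cite{ST} treats an isogeny class as a random subset of the moduli space. For $g\geq 10$ it suggests that $I(g,q)=q^{3g-3+o(1)}$.

In genus $2$ the isogeny classes which contain a Jacobian are classified, \cite{HNR}. In large genus little is known. An isogeny class can have many more than $q^{3g-3}$ members, so its size does not limit the number of Jacobians it contains. The large sieve applied to the $\ell$-adic representations, \cite{Kow}, gives an exponent smaller than $1$. Fibre products of $m$ elliptic curves over $\PP^1$ give the exponent $m/2$, but their genus is exponential in $m$. We are not aware of a lower bound for $I(g,q)$ whose exponent grows faster than $\log g$.

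\subsection{Main results}
We obtain an exponent which is a power of $g$.

\begin{theo}[Theorem \ref{genus:t}]\label{intro-genus:t}
Let $d\geq 1$ be an integer, $N\geq 1200d^2$ a prime and $p$ a prime congruent to $1$ modulo $N$. For every $g\geq 9dN$ there is a constant $c>0$ such that
$$I(g,q)\geq c\,q^{d/2}$$
for all sufficiently large powers $q$ of $p$.
\end{theo}

Write $e(g,p)$ for the lower limit of $\log I(g,q)/\log q$ along the powers of $p$.

\begin{coro}[Corollary \ref{density:c}]
For every $g\geq 30^3$, the inequality $e(g,p)\geq \frac12\lfloor g^{1/3}/30\rfloor$ holds on a set of primes of positive density. For fixed $0<\alpha<1/3$, the inequality $e(g,p)\geq g^{\alpha}$ holds on a set of primes of density $\frac{1-3\alpha}{1-\alpha}+o(1)$ as $g\to\infty$.
\end{coro}

These results fall short of the expected exponent $3g-3$. They also require a congruence condition on $p$, and the constants depend on $p$, so they say nothing about prime fields. We have not tried to optimize the numerical constants. On the families which we use, however, the zeta function takes almost as many values as it can.

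\begin{theo}[Theorem \ref{family:t}]\label{intro-family:t}
Let $d\geq 1$ and $\varepsilon>0$. For every sufficiently large prime $N$ and every prime $p\equiv 1 \pmod N$, there is a geometrically irreducible $d$-dimensional variety $V$ over $\Fp$ of monic squarefree polynomials of degree $6d+1$ with the following properties, for all sufficiently large powers $q$ of $p$.
\begin{itemize}
\item[(i)] The curves $y^N=f(x)$, with $f\in V(\Fq)$, have $\gg q^{d-\varepsilon}$ distinct zeta functions.
\item[(ii)] Each zeta function occurs for $\ll q^{d/2+\varepsilon}$ polynomials $f\in V(\Fq)$.
\end{itemize}
\end{theo}

The formal group of the Jacobian of $y^N=f(x)$ has many one-dimensional direct factors. Each of them defines a $p$-adic character of the fundamental group of its ordinary locus, whose value at a point is a Frobenius eigenvalue. We show that these characters are jointly equidistributed modulo a power of $p$ which grows with $q$.

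The Weil bound along curves saves only $q^{1/2}$ in the relevant character sums, and this cannot produce an exponent larger than $1$. We prove a saving of $q^{d/2}$ (Theorem \ref{sums:t}). For this the height stratifications of the different factors have to be mutually transversal. Each factor is versal by itself, and we deduce their mutual transversality from the fact that their Hasse invariants are forms of \textit{different degrees} (Lemma \ref{degrees:l}).

\subsection{Relations with previous works}
Katz uses Igusa curves in \cite{KatzLT} to study Frobenius traces modulo powers of $p$ in families of elliptic curves. The ramification of general unit-root characters on curves is studied by Kramer-Miller in \cite{KM}. Booher and Voloch recover a curve from the $L$-functions of its unramified abelian covers, \cite{BV}, but the genus of these covers grows with $q$. See also \cite{Vol} for a variant with Prym varieties.

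Our eigenspaces are those which, over $\mathbb{C}$, give the period maps to the ball of Deligne and Mostow, \cite{DM}. One-dimensional factors of formal Jacobians of cyclic covers appear, for example, in \cite{GM}. For a single formal group, Proposition \ref{clean:p} is a consequence of Drinfeld's regularity theorem, close to the results of Harris--Taylor and Boyer on unitary Shimura varieties, \cite{HT}, \cite{Boy}. Lemma \ref{degrees:l} extends the classical argument that a hyperplane section of a smooth complete intersection has isolated singularities. A related estimate for forms of differing degrees is used by Browning and Heath-Brown in \cite{BHB}.

\subsection{The structure of the article}
In \S\ref{igusa:s} we prove the character sum estimate for an arbitrary transversal family of one-dimensional formal groups. In \S\ref{transversal:s} we give a criterion for the existence of transversal subvarieties and we verify it for cyclic covers of the line. The counting results are deduced in \S\ref{counting:s}.

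\section{Notation and conventions}

\subsection{Varieties}

\subsubsection{}
Throughout, $p$ is an odd prime, $q$ is a power of $p$ and $\F$ is an algebraic closure of $\Fp$. A \textit{curve of genus $g$} is smooth, projective and geometrically connected. The cohomology of a variety over $\Fp$ is taken after extension of scalars to $\F$. The empty set has dimension $-1$. Constants implied by $\ll$ and $\gg$ may depend on $p$ and on the fixed geometric data. They never depend on $q$, nor on the level $M$ and the character $\chi$ introduced below.

\subsubsection{}\label{katz:ss}
We use the following theorem of Katz, \cite[Corollary of Theorem 1]{KatzB}. If $X\subseteq \A^m_\F$ is defined by $s$ equations of degree at most $\delta$, then
$$\sum_i\dim H^i_c(X,\Qlbar)\leq 6\cdot 2^s(s\delta+3)^{m+1}.$$
Any system of equations on $\A^m_\F$ has the same zero set as $m+1$ general linear combinations of its members. The sum is therefore $O_m(\delta^{m+1})$, whatever the number of equations.

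\subsection{Formal groups}

\subsubsection{}
Let $G$ be a one-dimensional commutative formal group law over an $\Fp$-algebra. Its multiplication by $p$ is a power series $[p](T)$ in $T^p$. The \textit{Hasse invariant} $v_j$ is the coefficient of $T^{p^j}$ in $[p](T)$. The ideals $(v_1,\dots,v_j)$ do not depend on the coordinate. The \textit{height} of $G$ at a point is the least $j$ such that $v_j$ does not vanish there. Where $v_1$ is invertible, $\Isom(G,\Gmh)$ is a pro-\'etale $\Zp^\times$-torsor, the \textit{Igusa tower}. Its quotient by $1+p^k\Zp$ is $\Isom(G[p^k],\mu_{p^k})$.

\subsubsection{}\label{LT:ss}
A formal group of height $h<\infty$ over $\F$ has a universal deformation in characteristic $p$ over $\F[[u_1,\dots,u_{h-1}]]$, and one can take the $u_j$ to be its first $h-1$ Hasse invariants, \cite{LT}. Suppose that $G$ is defined on a smooth variety and has height $h<\infty$ at an $\F$-point. The classifying morphism at this point is then formally smooth if and only if $dv_1,\dots,dv_{h-1}$ are linearly independent there. In this case we say that $G$ is \textit{versal} at the point.

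\section{Igusa towers}\label{igusa:s}

\subsection{First definitions}
Fix $n\geq 1$, a divisor $N$ of $p-1$ and a prime $\ell>p^n$. Put $R=\Fp[c_0,\dots,c_n]$. We let $\lambda\in\Gm$ act on $\A^{n+1}=\Spec R$ by multiplication by $\lambda^N$, so that each $c_i$ has degree $1$ and \textit{weight} $N$.

\begin{defi}
Let $a$ be a positive integer. A \textit{formal group of weight $a$} is a one-dimensional commutative formal group law over $R$ in which the coefficient of $T_1^iT_2^j$ is homogeneous of weight $a(i+j-1)$.
\end{defi}

Let $A$ be a finite set of positive integers and, for $a\in A$, let $G_a$ be a formal group of weight $a$. Its Hasse invariants $v_{a,j}$ are forms with
\begin{equation}\label{degree:e}
\deg v_{a,j}=a(p^j-1)/N.
\end{equation}
The height of $G_a$, and the property of being versal, thus make sense at the points of $\PP^n$. We denote by $H_a\subseteq\PP^n$ the zero scheme of $v_{a,1}$.

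\begin{cons}\label{sheaves:cons}
Put $\Gamma=\Zp^\times/\mu_{p-1}\simeq\Zp$. The action of $\Gm$ lifts to the Igusa tower of $G_a$ and commutes with $\Zp^\times$. The subgroup $\mu_N$ acts trivially on the base, so it acts on each fibre through $\mu_{p-1}\subseteq\Zp^\times$. The quotient of the tower by $\mu_{p-1}$ therefore descends to a $\Gamma$-torsor $\Ig_a$ on $\PP^n\setminus H_a$.

Let $M=p^{k-1}$ with $k\geq1$, and let $\Gamma_M=(\Z/p^k)^\times/\mu_{p-1}$ be the quotient of $\Gamma$ of order $M$. The \textit{support} of a character $\chi=(\chi_a):\Gamma_M^A\to\Qlbar^\times$ is the set $I$ of those $a$ with $\chi_a\neq 1$. The torsors $\Ig_a$ and the character $\chi$ define a lisse sheaf $\calL_\chi$, of rank one and finite order, on $\PP^n\setminus\bigcup_{a\in I}H_a$.
\end{cons}

\begin{defi}
Let $Y\subseteq \PP^n_{\Fp}$ be a smooth closed subscheme of pure dimension $d$. We say that $Y$ is \textit{transversal} to $(G_a)_{a\in A}$ if, at every $x\in Y(\F)$, the heights $h_a$ of the $G_a$ are finite and the forms $v_{a,j}$, for $a\in A$ and $1\leq j<h_a$, give part of a regular system of parameters of $Y$. For $I\subseteq A$ we write $U_I=Y\setminus\bigcup_{a\in I}H_a$.
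\end{defi}

\subsection{Clean extensions}
We first describe the Igusa tower of a universal deformation in terms of Drinfeld level structures.

\begin{lemm}\label{drinfeld:l}
Let $G$ be the universal deformation over $\Lambda=\F[[u_1,\dots,u_{h-1}]]$ of a formal group of height $h\geq 2$, and let $\calG$ be the associated $p$-divisible group over $\Spec\Lambda$.
\begin{itemize}
\item[(i)] The fundamental group of $\Spec \Lambda[1/u_1]$ acts on $\Hom(G,\Gmh)$ through the determinant of its action on the Tate module of the \'etale quotient of $\calG$.
\item[(ii)] For every $k\geq 1$ there are a finite $\Lambda$-algebra $S\simeq\F[[X_2,\dots,X_h]]$ with an action of $\GL_{h-1}(\Z/p^k)$, and a homomorphism $(\Z/p^k)^{h-1}\to\calG[p^k](S)$, with the following property. For every algebraically closed field $K$ over $\Lambda$, specialization identifies $\Hom_\Lambda(S,K)$ equivariantly with the set of surjections $(\Z/p^k)^{h-1}\to\calG[p^k](K)$.
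\end{itemize}
\end{lemm}

\begin{proof}
Let $\sigma$ be the Frobenius lift of $W(\F)[[u_1,\dots,u_{h-1}]]$ with $\sigma(u_i)=u_i^p$. Since $\calG$ has dimension one, Frobenius acts on a basis of the top exterior power of its contravariant Dieudonn\'e module by $p\epsilon$, with $\epsilon$ a unit. As $\F$ is algebraically closed, we can rescale the basis so that $\epsilon$ has constant term $1$. Rescaling again by $\prod_{i\geq 0}\sigma^i(\epsilon)$, we get $\epsilon=1$. Over the perfection of the fraction field of $\Lambda$, the tensor product of the Dieudonn\'e module of the multiplicative part and the determinant of that of the \'etale part is therefore the module of $\mu_{p^\infty}$. This is (i).

For (ii), let $D$ be the ring which classifies deformations over $W(\F)$-algebras with a Drinfeld structure $\phi$ of level $p^k$. By \cite[Proposition 4.3]{Dri}, it is finite flat over the Lubin--Tate ring and it is regular, with parameters $X_i=\phi(e_i)$ for $1\leq i\leq h$. Its points in a geometric fibre are the surjections $(\Z/p^k)^h\to\calG[p^k](K)$, see \cite[\S II.2]{HT}. Put $S=D/(X_1)$. In $S$ both $\phi(0)$ and $\phi(p^{k-1}e_1)$ vanish. Thus $T^2$ divides $[p](T)$, and $p=0$. It follows that $S\simeq\F[[X_2,\dots,X_h]]$. Its geometric points are the surjections which kill $e_1$, and $\GL_{h-1}(\Z/p^k)$ acts through the span of $e_2,\dots,e_h$.
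\end{proof}

\begin{prop}\label{clean:p}
Let $Y$ be transversal of dimension $d$, let $\chi$ be a character with non-empty support $I$, and let $j:U_I\hookrightarrow Y$ be the inclusion. Then $j_!\calL_\chi\to Rj_*\calL_\chi$ is an isomorphism. In particular, $H^i_c(U_I,\calL_\chi)=0$ for $i\neq d$.
\end{prop}

\begin{proof}
The second assertion follows from the first by Artin vanishing and Poincar\'e duality, because $Y$ is projective and $U_I$ is smooth and affine. By Nakayama's lemma, it is enough to prove the first one for the reduction of $\calL_\chi$ to a finite field of characteristic $\ell$. We use these coefficients in the rest of the proof.

Let $x\in (Y\setminus U_I)(\F)$ and let $\calO$ be the completed local ring of $Y_\F$ at $x$. By regular base change, \cite[Expos\'e XIV]{ILO}, the stalk of $Rj_*\calL_\chi$ at $x$ is the cohomology of the inverse image of $U_I$ in $\Spec\calO$. We have to show that it vanishes. The factors of $\calL_\chi$ with $x\notin H_a$ are constant over $\calO$. We may discard them and assume that $h_a\geq 2$ for every $a\in I$.

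Pull the $G_a$ back to $\calO$ along a local section of $\A^{n+1}\setminus\{0\}\to\PP^n$. Let $\Lambda_a$ and $S_a$ be the rings of Lemma \ref{drinfeld:l} for the height $h_a$. By transversality, $\calO$ is a power series ring over the completed tensor product of the $\Lambda_a$. Hence
$$S=\calO\otimes_{\widehat{\bigotimes}_a\Lambda_a}\widehat{\bigotimes}_a S_a$$
is a power series ring over $\F$. It carries an action of $\Delta=\prod_{a\in I}\GL_{h_a-1}(\Z/p^k)$, a group of order prime to $\ell$. Let $Z\subseteq \Spec S$ be the inverse image of $\bigcup_{a\in I}H_a$.

By Lemma \ref{drinfeld:l}.(ii), the morphism from $\Spec S\setminus Z$ to the $\Delta$-torsor of bases of the \'etale parts of the $p^k$-torsion groups is finite and bijective on geometric points. It is therefore a universal homeomorphism. By Lemma \ref{drinfeld:l}.(i), the stalk is the $\eta$-isotypic part of $H^*(\Spec S\setminus Z)$, where $\eta=\prod_a\chi_a^{\pm1}\circ\det$. Since $S$ is strictly local and $\eta\neq 1$, it suffices to show that the $\eta$-isotypic part of $H^*_Z(\Spec S)$ vanishes.

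We claim that $\eta$ is non-trivial on the stabilizer of every geometric point of $Z$. At such a point some $G_a$ has height at least $2$. The corresponding surjection from $(\Z/p^k)^{h_a-1}$ then has a free target of smaller rank, so its kernel contains a basis vector. Multiplying this vector by a unit, and fixing the other vectors of a basis, preserves the surjection. These automorphisms have arbitrary determinant, which proves the claim.

By taking successive singular loci, we stratify $Z$ by $\Delta$-stable regular locally closed subschemes. Since $S$ is regular, absolute purity, \cite[Expos\'e XVI]{ILO}, identifies the cohomology with supports in a connected component $Z'$ of a stratum with the cohomology of $Z'$, up to shift and twist. This identification is equivariant. The stabilizer of a geometric generic point of $Z'$ acts trivially on $Z'$, and $\eta$ is non-trivial on it. By Frobenius reciprocity, the $\Delta$-orbit of $Z'$ contributes nothing to the $\eta$-isotypic part. The long exact sequences of the stratification give the required vanishing.
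\end{proof}

\subsection{Betti numbers}
We need a bound for the middle cohomology which is polynomial in $M$. It is essential that its degree does not depend on the number of towers.

\begin{prop}\label{betti:p}
In the situation of Proposition \ref{clean:p}, we have
$$\dim H^d_c(U_I,\calL_\chi)\ll M^{3(n+d+5)}.$$
\end{prop}

\begin{proof}
We work over $\F$. Write the universal isomorphism $G_a\to\Gmh$ as $\varphi(T)=1+\sum_{i\geq 1}b_{a,i}T^i$. The function $b_{a,i}$ on the Igusa tower has weight $ai$. Comparing the coefficients of $T^{pi}$ in $\varphi(T)^p=\varphi([p](T))$, we find
$$b_{a,i}^p\in R\,b_{a,1}+\dots+R\,b_{a,i}.$$
In particular the $b_{a,i}$ are integral over $R$.

Put $v=\prod_{a\in I}v_{a,1}$ and let $E$ be the fibre product over $\Spec R[1/v]$ of the covers $\Isom(G_a[p^k],\mu_{p^k})$, for $a\in I$. On this locus $G_a[p^k]$ is defined by $T^{p^k}=0$. Thus $\calO(E)$ is generated as an algebra by the $b_{a,i}$ with $i<p^k$. By the relations above, it is spanned as an $R[1/v]$-module by the monomials in these generators with all exponents smaller than $p$. These monomials have weight $\ll M^2$.

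Let $E_\chi$ be the quotient of $E$ by the kernel of $\chi$. It is a cyclic \'etale cover of degree at most $M$. The trace $\calO(E)\to\calO(E_\chi)$ is surjective and preserves weights. The traces of the monomials therefore span an $\F$-vector space $W$ of functions on $E_\chi$ which separates the points of each geometric fibre. Every element of $W$ is integral over $R$ and is a sum of homogeneous elements of weight $\ll M^2$.

Let $\widetilde U\subseteq\A^{n+1}\setminus\{0\}$ be the inverse image of $U_I$, and let $X$ be the restriction of $E_\chi$ to $\widetilde U$. The pairs of distinct points of $X$ in the same fibre form a variety of dimension $d+1$. Hence $d+2$ general elements $w_1,\dots,w_{d+2}$ of $W$ separate all these pairs, and they define a closed immersion $X\hookrightarrow\widetilde U\times\A^{d+2}$. If $t_1,\dots,t_{d+2}$ are the coordinates of $\A^{d+2}$, the image is the set of points where
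$$\Nm_{\calO(E_\chi)/R[1/v]}\Big(\sum_i\xi_i(t_i-w_i)\Big)$$
vanishes identically in the variables $\xi_i$. The coefficients of this norm lie in $R[t_1,\dots,t_{d+2}]$, because $R$ is normal, and they have degree $\ll M^3$. After adding one variable to invert $v$, we have presented $X$ as a closed subset of $\A^{n+d+4}$ defined by equations of degree $\ll M^3$. By \S\ref{katz:ss}, the sum of its compactly supported Betti numbers is $\ll M^{3(n+d+5)}$.

Finally, $H^*_c(\widetilde U,\calL_\chi)$ is a direct summand of $H^*_c(X,\Qlbar)$. By Proposition \ref{clean:p} and the Leray spectral sequence of the $\Gm$-torsor $\widetilde U\to U_I$, we have $H^{d+2}_c(\widetilde U,\calL_\chi)\simeq H^d_c(U_I,\calL_\chi)(-1)$.
\end{proof}

\subsection{Character sums}
For $x\in U_A(\Fq)$, let $\gamma(x)\in\Gamma^A$ be the Frobenius element of the product of the torsors $\Ig_a$. We regard the values of $\chi$ as complex numbers.

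\begin{theo}\label{sums:t}
Let $Y$ be transversal of dimension $d$ and put $\kappa=3(n+d+5)$. For every non-trivial character $\chi$ of $\Gamma_M^A$ we have
$$\Big|\sum_{x\in U_A(\Fq)}\chi(\gamma(x))\Big|\ll M^{\kappa}q^{d/2}.$$
\end{theo}

\begin{proof}
Let $I$ be the support of $\chi$. For $J\subseteq A\setminus I$ put $Y_J=Y\cap\bigcap_{a\in J}H_a$. If $Y_J$ is not empty, it is smooth of dimension $d-\#J$ and transversal to $(G_a)_{a\in I}$. By inclusion and exclusion, our sum is an alternating sum of the corresponding sums over $(Y_J\cap U_I)(\Fq)$. We apply Propositions \ref{clean:p} and \ref{betti:p} to each $Y_J$. By the trace formula and \cite[Th\'eor\`eme 3.3.1]{Weil2}, the sum attached to $J$ is $\ll M^\kappa q^{(d-\#J)/2}$.
\end{proof}

\section{Transversal subvarieties}\label{transversal:s}

\subsection{Forms of different degrees}
The following lemma reduces transversality to a condition on each formal group separately.

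\begin{lemm}\label{degrees:l}
Let $F_1,\dots,F_c$, with $c\geq 1$, be forms on $\PP^n_\F$ of degrees $\delta_1>\dots>\delta_c>0$, with common zero set $X$. Let $B\subseteq\PP^n_\F$ be a closed subset such that no $dF_i$ vanishes at a point of $X\setminus B$. Then the subset of $X$ where $dF_1,\dots,dF_c$ are linearly dependent has dimension at most $\dim B+c-1$.
\end{lemm}

\begin{proof}
Let $\Sigma_i$ be the union of $X\cap B$ and the subset of $X$ where $dF_1,\dots,dF_i$ are dependent. These sets are closed and $\Sigma_1=X\cap B$. It is enough to show that $\dim\Sigma_i\leq\dim\Sigma_{i-1}+1$.

If this fails, we can cut $\Sigma_i$ with general hyperplanes and find a complete integral curve $C\subseteq\Sigma_i\setminus\Sigma_{i-1}$. Along $C$ the differentials $dF_1,\dots,dF_{i-1}$ are everywhere independent and $dF_i$ lies in their span. Thus $dF_i=\sum_{j<i}\lambda_j\,dF_j$ with $\lambda_j\in H^0(C,\calO(\delta_i-\delta_j))$. These line bundles have negative degree, so $dF_i$ vanishes on $C$. This is impossible, as $C$ does not meet $B$.
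\end{proof}

\begin{prop}\label{bertini:p}
Let $d\geq 1$ and suppose that $\max A<2\min A$. Suppose also that there is a non-empty closed subset $B\subseteq\PP^n_{\Fp}$, of codimension at least $2d+1$, outside which every $G_a$ is versal. Then, for every hypersurface $D\subseteq\PP^n_{\Fp}$, there is a geometrically irreducible transversal subvariety $Y$ of dimension $d$, defined over $\Fp$ and not contained in $D$.
\end{prop}

\begin{proof}
If $j>j'$, then $(p^j-1)/(p^{j'}-1)>p$. The degrees (\ref{degree:e}) are therefore pairwise distinct. For a family $\mathbf{m}=(m_a)_{a\in A}$ of non-negative integers with $1\leq|\mathbf{m}|=\sum_a m_a\leq d+1$, let $X_{\mathbf{m}}$ be the zero scheme of the $v_{a,j}$ with $j\leq m_a$. At a point of $X_{\mathbf{m}}\setminus B$ none of their differentials vanishes, by versality. Let $\Sigma$ be the union of $B$ and of the subsets of the $X_{\mathbf{m}}$ where these differentials are dependent. By Lemma \ref{degrees:l},
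$$\dim\Sigma\leq\dim B+d\leq n-d-1.$$
Each $X_{\mathbf{m}}\setminus\Sigma$ is smooth of codimension $|\mathbf{m}|$, or empty.

Given finitely many smooth locally closed subschemes of $\PP^n_{\Fp}$, there is a hypersurface over $\Fp$ which meets all of them transversally. Indeed, consider the forms which vanish at no closed point of degree less than $e$. By Poonen's Bertini theorem, \cite[Theorem 1.2]{Poo}, those which are transversal to a given smooth $X$ of pure dimension $s$ have relative density $\prod(1-p^{-(s+1)\deg x})$, where $x$ runs over the closed points of $X$ of degree at least $e$. This density tends to $1$ as $e\to\infty$.

We apply this $n-d$ times in succession. We start with $\PP^n$, the schemes $X_{\mathbf{m}}\setminus\Sigma$, and the strata of smooth stratifications of $\Sigma$ and $D$. We obtain a smooth complete intersection $Y$ of dimension $d$, which is geometrically irreducible and not contained in $D$. It misses $\Sigma$ and the $X_{\mathbf{m}}$ with $|\mathbf{m}|=d+1$, and it meets the other $X_{\mathbf{m}}$ transversally. At a point of $Y$ we thus have $\sum_a(h_a-1)\leq d$. Taking $m_a=h_a-1$, we see that $Y$ is transversal.
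\end{proof}

\subsection{Cyclic covers of the line}

\begin{nota}\label{data:n}
From now on $d\geq 1$, $n=6d+1$, and $N>n$ is a prime which divides $p-1$. We identify $\A^{n+1}$ with the space of polynomials $f=\sum c_ix^i$ of degree at most $n$. We put
$$A=\Big\{a\in\Z\ \Big|\ \frac{N}{4d+1}<a<\frac{2N}{6d+1}\Big\},\qquad r=\#A,$$
and we assume that $r\geq 1$. Note that $\max A<2\min A$ and
\begin{equation}\label{r:e}
r>\frac{N}{12d+2}-1.
\end{equation}
Let $B\subseteq\PP^n$ be the set of polynomials which have degree at most $4d$ or a root of multiplicity at least $3d+1$. It is closed, of codimension $\min(2d+1,3d)=2d+1$.
\end{nota}

\begin{cons}
Over $\A^{n+1}$, consider the finite flat cover $C$ of $\PP^1$ defined by the algebra
$$\bigoplus_{i=0}^{N-1}\calO\big(-\lceil in/N\rceil\infty\big)\,y^i,\qquad y^N=f(x).$$
It is a proper flat family whose coherent cohomology is free and commutes with base change, with $h^0=1$. Its Picard functor is therefore a smooth algebraic space, \cite[\S\S8.3--8.4]{BLR}. The formal completion along the zero section is a formal Lie group with Lie algebra $H^1(C,\calO)$.

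The group $\mu_N$ acts on $C$ by multiplication on $y$. Since $N$ divides $p-1$, the idempotents of $\Zp[\mu_N]$ split this formal group into $N$ factors. For $a\in A$ we have $\lceil an/N\rceil=2$, so the factor $G_a$ with Lie algebra $H^1(\PP^1,\calO(-2))\,y^a$ has dimension one. The action $(f,x,y)\mapsto(\lambda^Nf,x,\lambda y)$ of $\Gm$ makes $G_a$ equivariant, and the basis $y^a/x$ of its Lie algebra has weight $a$. We choose a homogeneous coordinate, which exists because $\Gm$ is linearly reductive. Then $G_a$ is a formal group of weight $a$.

If $f$ is squarefree of degree $n$, the fibre $C_f$ is the smooth projective model of $y^N=f(x)$. Its genus is $g_0=3d(N-1)$.
\end{cons}

\begin{prop}\label{versal:p}
For every $a\in A$, the formal group $G_a$ is versal outside $B$.
\end{prop}

\begin{proof}
Let $f=c\prod_{s=1}^t(x-z_s)^{e_s}$, with distinct $z_s$, represent an $\F$-point outside $B$, and put $m=\deg f$. It is enough to prove versality along the family obtained by moving the $z_s$ and keeping $c$ and the $e_s$ fixed. Let $Z$ be the space of such configurations. The algebra
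$$\bigoplus_{i=0}^{N-1}\calO\Big(\sum_s\lfloor ie_s/N\rfloor z_s-\lceil im/N\rceil\infty\Big)\,y^i$$
defines a smooth proper family of connected curves $\widetilde C\to Z$, which normalizes the fibres of $C$. By the choice of $A$ and $B$ we have $ae_s<N$ and $N<am<2N$. The summands of index $a$ of the two algebras are therefore equal. Consequently, pull-back identifies $G_a$ over $Z$ with the formal group of a direct factor $\calG$ of the $p$-divisible group of the Jacobian $J$ of $\widetilde C$. In particular, $G_a$ has finite height.

We now consider first-order deformations of the fibres at $f$. The equivariant deformations of the tame cover $\widetilde C_f$ all come from moving its branch points, and their cotangent space is $H^0(\widetilde C_f,\omega^{\otimes 2})^{\mu_N}$. The codifferential of the map $\Def(\widetilde C_f)\to\Def(J_f)$ is the multiplication
$$H^0(\omega)\otimes H^0(\omega)\to H^0(\omega^{\otimes 2}),$$
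see \cite[\S2]{OS}. By the theorems of Serre--Tate and Grothendieck--Messing, \cite[Chapter V]{Mes}, the cotangent space of $\Def(\calG_f)$ is the summand $(\Lie\calG_f)^\vee\otimes(\Lie\calG_f^\vee)^\vee$ of the source. It is the tensor product of two eigenspaces of $H^0(\omega)$ with inverse characters, and the first of them is a line. Multiplication by a non-zero differential is injective. Hence $Z\to\Def(\calG_f)$ is surjective on tangent spaces.

Finally, $\calG_f$ is the product of its connected and \'etale parts. The morphism $\Def(\calG_f)\to\Def(G_{a,f})$ thus has a section, given by adding a constant \'etale group. It follows that $Z\to\Def(G_{a,f})$ is surjective on tangent spaces, which is the assertion by \S\ref{LT:ss}.
\end{proof}

\section{Counting isogeny classes}\label{counting:s}

\subsection{The families of cyclic covers}
We keep Notation \ref{data:n}, and we put $\kappa=3(n+d+5)=21d+18$. By (\ref{r:e}), the integer $r$ tends to infinity with $N$, while $\kappa$ does not change. The next result therefore implies Theorem \ref{intro-family:t}.

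\begin{theo}\label{family:t}
There is a geometrically irreducible $d$-dimensional variety $V$ over $\Fp$ of monic squarefree polynomials of degree $n$ such that the following holds for all sufficiently large $q$.
\begin{itemize}
\item[(i)] The curves $C_f$, with $f\in V(\Fq)$, have $\gg q^{dr/(r+2\kappa)}$ distinct zeta functions.
\item[(ii)] Each zeta function occurs for $\ll q^{d-dr/(2r+2\kappa)}$ polynomials $f\in V(\Fq)$.
\end{itemize}
\end{theo}

\begin{proof}
Let $D\subseteq\PP^n$ be the hypersurface of polynomials which have degree less than $n$ or a multiple root. By Propositions \ref{bertini:p} and \ref{versal:p}, there is a geometrically irreducible transversal $Y$ of dimension $d$ which is not contained in $D$. We take $V=U_A\setminus D$ and we represent its points by monic polynomials. It is a dense open subset of $Y$, so $\#V(\Fq)\gg q^d$ for large $q$.

Let $f\in V(\Fq)$. Each $G_{a,f}$ is a direct factor of height one of the formal group of the Jacobian of $C_f$. Its Cartier dual is an \'etale direct factor of height one of the $p$-divisible group of this Jacobian. Frobenius thus acts on $\Hom(G_{a,f},\Gmh)$ by a root of the Weil polynomial of $C_f$. It follows that
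\begin{equation}\label{finite:e}
\text{the zeta function of $C_f$ leaves at most $(2g_0)^r$ possibilities for $\gamma(f)$.}
\end{equation}

For $\gamma\in\Gamma_M^A$, let $\nu(\gamma)$ be the number of $x\in U_A(\Fq)$ such that $\gamma(x)$ maps to $\gamma$. The group $\Gamma_M^A$ has order $M^r$. By Theorem \ref{sums:t}, Parseval's identity and Fourier inversion give
$$\sum_\gamma\nu(\gamma)^2\ll \frac{q^{2d}}{M^r}+M^{2\kappa}q^d,
\qquad
\max_\gamma\nu(\gamma)\ll\frac{q^d}{M^r}+M^\kappa q^{d/2}.$$

In the first inequality take for $M$ the largest power of $p$ which does not exceed $q^{d/(r+2\kappa)}$. The right-hand side is then $\ll q^{2d-dr/(r+2\kappa)}$. By the Cauchy--Schwarz inequality, the image of $V(\Fq)$ in $\Gamma_M^A$ has at least
$$\frac{(\#V(\Fq))^2}{\sum_\gamma\nu(\gamma)^2}\gg q^{dr/(r+2\kappa)}$$
elements. Together with (\ref{finite:e}), this proves (i). For (ii) we use (\ref{finite:e}) and the second inequality, with $M$ the largest power of $p$ which does not exceed $q^{d/(2r+2\kappa)}$.
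\end{proof}

\subsection{Curves of arbitrary genus}

\begin{theo}\label{genus:t}
Let $d\geq 1$ be an integer, $N\geq 1200d^2$ a prime and $p\equiv 1\pmod N$. If $g\geq 9dN$, then $I(g,q)\gg q^{d/2}$ for all sufficiently large powers $q$ of $p$.
\end{theo}

\begin{proof}
By (\ref{r:e}) we have $r>85d-1\geq 2\kappa$. Theorem \ref{family:t} then gives $\gg q^{d/2}$ curves of genus $g_0=3d(N-1)$ with distinct zeta functions. We show that each of these curves $C$ has a double cover of genus $g$.

Put $t=g-2g_0+1$. Since $g\geq 3g_0$, we have $t\geq g_0+1$. A curve over a finite field has line bundles of every degree, so we can choose $\calM$ of degree $t$ on $C$. The bundle $\calM^{\otimes 2}$ is very ample. Its sections with non-reduced divisor lie on the cone over the dual variety, hence on a hypersurface whose degree is bounded in terms of $g$. When $q$ exceeds this bound, there is a section over $\Fq$ with reduced divisor. As $p$ is odd, its square root defines a double cover of $C$ with $2t$ geometric branch points. This cover is a curve of genus $2g_0-1+t=g$.

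The Weil polynomial of $C$ divides that of the cover, and a polynomial of degree $2g$ has at most $2^{2g}$ monic divisors. The covers therefore have $\gg q^{d/2}$ distinct zeta functions.
\end{proof}

\begin{coro}\label{density:c}
For every $g\geq 30^3$, the inequality $e(g,p)\geq \frac12\lfloor g^{1/3}/30\rfloor$ holds on a set of primes of positive density. For fixed $0<\alpha<1/3$, the inequality $e(g,p)\geq g^{\alpha}$ holds on a set of primes of density $\frac{1-3\alpha}{1-\alpha}+o(1)$ as $g\to\infty$.
\end{coro}

\begin{proof}
For the first assertion take $d=\lfloor g^{1/3}/30\rfloor$ and a prime $N$ between $1200d^2$ and $2400d^2$. Then $9dN\leq 21600d^3\leq g$, so Theorem \ref{genus:t} applies to every $p\equiv 1\pmod N$.

For the second one take $d=\lceil 2g^\alpha\rceil$. The theorem applies as soon as $p-1$ has a prime factor $N$ with $1200d^2\leq N\leq g/(9d)$. By the theorems of Dirichlet and Mertens, the remaining primes have density
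$$\prod_{\substack{N \text{ prime}\\ 1200d^2\leq N\leq g/(9d)}}\Big(1-\frac1{N-1}\Big)=(1+o(1))\frac{\log(1200d^2)}{\log(g/(9d))}=\frac{2\alpha}{1-\alpha}+o(1).$$
The complement has the stated density.
\end{proof}

\end{document}
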